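\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\An}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\dd}{\mathfrak d}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Acr}{Acr}
\DeclareMathOperator{\Cir}{Cir}
\DeclareMathOperator{\Var}{Var}

\title{Differentiability of the dimension of\\ Liouville quantum gravity for $\gamma\in(0,2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

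\begin{document}
\maketitle

\begin{abstract}
We prove that the Hausdorff dimension $d_\gamma$ of $\gamma$-Liouville quantum gravity (LQG) is a continuously differentiable function of $\gamma\in(0,2)$, and we identify its derivative in terms of geodesics. Almost surely, the length measure of every $\gamma$-LQG geodesic has exact Euclidean dimension $(4-\gamma^2)/(2(d_\gamma-\gamma d_\gamma'))$. Thus the LQG metric has no first-order phase transition in this range of $\gamma$, and computing $d_\gamma$ is equivalent to computing the dimension of geodesic length. The main inputs are confluence of geodesics and uniqueness of the LQG metric.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $\gamma\in(0,2)$ and let $h$ be a whole-plane Gaussian free field (GFF). Liouville quantum gravity (LQG) is the random geometry formally described by $e^{\gamma h}(dx^2+dy^2)$. Its distance function $D_h$ was constructed in~\cite{DDDF,GMuniq}. The scaling rules of $D_h$ involve the parameters
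\begin{equation}\label{eq:xiQ}
\xi=\frac{\gamma}{d_\gamma},\qquad Q=\frac2\gamma+\frac\gamma2 .
\end{equation}
Here $d_\gamma>2$ is the exponent introduced in~\cite{DZZ,DG}. It is the Hausdorff dimension of $(\C,D_h)$~\cite{GPkpz}, and it is the volume growth exponent of several families of random planar maps~\cite{DG}.

Understanding $d_\gamma$ is a central open problem of the subject. The only known value is $d_{\sqrt{8/3}}=4$. The formula predicted by Watabiki~\cite{Wat} is false for small $\gamma$~\cite{DGos}. Simulations~\cite{BB} are close to the expression
\begin{equation}\label{eq:quad}
2+\frac{\gamma^2}{2}+\frac{\gamma}{\sqrt6}
\end{equation}
put forward in~\cite{DG}. Rigorous bounds are given in~\cite{DG,GPbounds}, with a recent improvement in~\cite{Imp}. As for regularity, $d_\gamma$ and $\xi$ are continuous and strictly increasing in $\gamma$~\cite[Theorem 1.2 and Proposition 1.7]{DG}, and $\xi Q$ is a Lipschitz function of $\xi$~\cite{GPbounds}. This gives differentiability almost everywhere. To our knowledge, differentiability was not known at any specified $\gamma$, not even at $\sqrt{8/3}$.

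A second group of open problems concerns the Euclidean geometry of $D_h$-geodesics. Gwynne and Miller~\cite{GMconf} proved that geodesics aimed at a fixed point merge before they reach it. Bhatia and Kavvadias~\cite{BK} strengthened this confluence property to one which holds for all geodesics at once. Geodesics are not SLE curves~\cite{MQ}, and their Euclidean dimension exceeds one~\cite{FG}. See~\cite{BBG,BKext} for results on the behavior of the surface along them.

This paper links the two groups of problems. We show that $d_\gamma$ is of class $C^1$, and that its derivative determines the Euclidean dimension of the length measure of a geodesic.

There is a natural mechanism which could produce a corner in $d_\gamma$. A distance is a minimum over paths. If two families of paths, running through points of different thickness for $h$, were optimal on the two sides of some parameter value, then the exponent would have a corner there. We use confluence to show that two such families cannot coexist for one value of $\gamma$. We use the uniqueness of the LQG metric to show that this conclusion is stable when $\gamma$ is varied.

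\subsection{Weak LQG metrics}

A \emph{continuous length metric} is a metric $\dd$ on $\C$ which induces the Euclidean topology and in which distances are infima of lengths of paths. For continuous $f$, we write $e^f\cdot\dd$ for the length metric in which a path $P$, parameterized by $\dd$-length, has length $\int e^{f(P(t))}\,dt$.

We recall from~\cite{DFGPS,GMconf} that a \emph{weak $\gamma$-LQG metric} is a measurable map $g\mapsto D_g$ from distributions to metrics on $\C$ with the following properties. In the first four, $g$ is a whole-plane GFF plus a possibly random continuous function.
\begin{enumerate}[I.]
\item \textbf{Length space.} A.s., $D_g$ is a continuous length metric.
\item \textbf{Locality.} For each open $U$, the $D_g$-lengths of paths in $U$ are a.s.\ determined by $g|_U$.
\item \textbf{Weyl scaling.} A.s., $D_{g+f}=e^{\xi f}\cdot D_g$ for all continuous $f$.
\item \textbf{Translation invariance.} For each $z$, a.s.\ $D_{g(\cdot+z)}=D_g(\cdot+z,\cdot+z)$.
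\item \textbf{Tightness across scales.} Let $h_r(z)$ be the average of the GFF $h$ on the circle of radius $r$ about $z$. There are constants $\mathfrak c_r$ such that the laws of $\mathfrak c_r^{-1}e^{-\xi h_r(0)}D_h(r\cdot,r\cdot)$, $r>0$, are tight for local uniform convergence, and all their limit points are carried by metrics inducing the Euclidean topology. For some $C$, we have $C^{-1}t^C\le\mathfrak c_{tr}/\mathfrak c_r\le Ct^{-C}$ for all $r>0$ and $t\in(0,1)$.
\end{enumerate}

\begin{thm}[{\cite[Theorems 1.2 and 1.9]{GMuniq}}]\label{thm:uniq}
There is a weak $\gamma$-LQG metric with $\mathfrak c_r=r^{\xi Q}$ such that, for each $r>0$ and $z\in\C$, a.s.\ $D_g(r\cdot+z,r\cdot+z)=D_{g(r\cdot+z)+Q\log r}$. Every weak $\gamma$-LQG metric with the same constants $\mathfrak c_r$ is a.s.\ a deterministic multiple of this one.
\end{thm}

From now on $h$ is a whole-plane GFF with $h_1(0)=0$, and $D=D_h$ is the metric of Theorem~\ref{thm:uniq}.

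\subsection{Main results}

\begin{thm}[Differentiability of the dimension]\label{thm:main}
The function $\gamma\mapsto d_\gamma$ is continuously differentiable on $(0,2)$, and $d_\gamma>\gamma d'_\gamma$.
\end{thm}

Geodesics are always non-constant and parameterized by length. The \emph{length measure} $\mu_P$ of a geodesic $P:[0,T]\to\C$ is the image under $P$ of Lebesgue measure on $[0,T]$. Define
\begin{equation}\label{eq:Delta}
\Delta_\gamma:=\frac{4-\gamma^2}{2(d_\gamma-\gamma d'_\gamma)} .
\end{equation}

\begin{thm}[Dimension of geodesic length]\label{thm:dim}
Let $\gamma\in(0,2)$. Almost surely, for every $D_h$-geodesic $P$ and $\mu_P$-a.e.\ $z$,
\[
\lim_{r\to0}\frac{\log\mu_P(B_r(z))}{\log r}=\Delta_\gamma
\qquad\text{and}\qquad
\lim_{r\to0}\frac{h_r(z)}{\log r^{-1}}=Q-\frac{\Delta_\gamma}{\xi},
\]
where $B_r(z)$ is the Euclidean ball.
\end{thm}

The usual KPZ formula does not apply to a geodesic, which is not independent of $h$. Theorem~\ref{thm:dim} is a substitute for it. Integrating~\eqref{eq:Delta} from the known value $d_{\sqrt{8/3}}=4$ gives the following.

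\begin{cor}
The dimension $\Delta_\gamma$ of geodesic length is continuous in $\gamma$, and
\[
\frac{d_\gamma}{\gamma}=\sqrt6+\int_\gamma^{\sqrt{8/3}}\frac{4-s^2}{2s^2\Delta_s}\,ds .
\]
In particular, $d_\gamma$ equals~\eqref{eq:quad} on an open interval containing $\sqrt{8/3}$ if and only if $\Delta_\gamma=1$ on that interval.
\end{cor}

For comparison, Watabiki's prediction reads $\xi Q=1-\xi^2$ and would give $\Delta_\gamma=1+\xi^2$.

\begin{remark}
We do not compute $d_\gamma$, and we prove no regularity beyond $C^1$. Theorem~\ref{thm:dim} shows that the range of a geodesic has Euclidean dimension at least $\Delta_\gamma$, but we do not claim equality.
\end{remark}

We now describe the proof. Let $H_n(z):=h_{2^{-n}}(z)$. We change the parameter from $\xi$ to $\xi+\delta$ on the first $n$ dyadic scales by means of the \emph{tilted metric}
\begin{equation}\label{eq:tilt}
D^{\delta,n}:=e^{\delta H_n}\cdot D .
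\end{equation}
The growth rate in $n$ of tilted distances is the increment of $\xi Q$ between the two parameters. The $\delta$-derivative of the logarithm of a tilted distance is the average of $H_n$ along a tilted geodesic. We must therefore show that this average is close to $\alpha n\log2$, for one constant $\alpha$, when $\delta$ is small and fixed and $n\to\infty$.

In Section~\ref{sec:stab} we show that $D^{\delta,n}$ is close to a multiple of $D$, \emph{uniformly in $n$}. In Section~\ref{sec:zo} we prove a zero-one law along $D$-geodesics, which produces $\alpha$. Together these results say that tilted geodesics behave correctly in any given square with high probability. A geodesic could still place most of its length in the exceptional squares, and we exclude this in Section~\ref{sec:thick}.

Several of the techniques come from earlier work. Comparing two parameters along a geodesic for one of them is the method of~\cite{GPbounds}. Comparing two metrics through good annuli is from~\cite{GMlocal}. Rerouting a geodesic by a Cameron--Martin shift of the field is used in~\cite{GMuniq,DGuniq,BK}. Continuity of the metric itself in $\gamma$ has been studied by Kavvadias; see~\cite{Kav}. Proposition~\ref{prop:stab} is a statement of that kind, which we prove directly in the form we need.

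\subsection{Basic notation}

We write $B_r=B_r(0)$, $\An_{r,s}(z)=B_s(z)\setminus\ol{B_r(z)}$ and $\An_{r,s}=\An_{r,s}(0)$. A \emph{level-$j$ square} $b$ is a half-open dyadic square of side $2^{-j}$. Its center is $z_b$, and $\wh b$ is the concentric square with $7$ times the side length. A point belongs to $49$ of the squares $\wh b$ of a given level.

For a continuous length metric $\dd$, let $\Acr(z,r;\dd):=\dd(\partial B_r(z),\partial B_{2r}(z))$. Let $\Cir(z,r;\dd)$ be the infimum of the lengths of Jordan curves in $\An_{2r,3r}(z)$ which surround $z$.

For $z\in\C$ and $j\in\Z$, the field $h^{z,j}:=h(2^{-j}\cdot+z)-H_j(z)$ has the law of $h$. By Theorem~\ref{thm:uniq} and Weyl scaling,
\begin{equation}\label{eq:scale}
D_h^{\delta,n}(2^{-j}u+z,2^{-j}v+z)=2^{-\xi Qj}e^{(\xi+\delta)H_j(z)}D^{\delta,n-j}_{h^{z,j}}(u,v).
\end{equation}
We identify an event with the corresponding set of fields. All $\sigma$-algebras are completed, so that the events below which quantify over paths or metrics are measurable.

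\section{Preliminaries}

In this section we collect estimates for the field and the metric, the form of confluence that we use, two independence lemmas, and a deterministic comparison lemma.

\subsection{Basic estimates for the field and the metric}

\begin{lem}\label{lem:circ}
There is a universal constant $C_0$ such that for each $R>0$ and $q>2$ there is $c>0$ for which, with probability $1-O(2^{-cn})$, the following hold for all $z\in B_R$ and $0\le i\le n$.
\begin{enumerate}[(a)]
\item If $|w-z|\le4\cdot2^{-i}$ and $r\in[2^{-i-1},2^{-i}]$, then
\[|h_r(w)-H_i(z)|\le C_0\sqrt n\,\big(2^i|w-z|+|2^ir-1|\big)^{1/4}.\]
\item $\sum_{l=0}^{n-1}(H_{l+1}(z)-H_l(z))^2\le C_0n$.
\item $|H_i(z)|\le qn\log2$.
\end{enumerate}
\end{lem}
\begin{proof}
The Gaussian process $h_r(w)$ is locally H\"older of every order less than $1/2$~\cite[Proposition 3.1]{DS}. By Fernique's theorem, its $1/4$-H\"older seminorm on $\ol{B_6}\times[1/2,1]$ has a Gaussian tail. Apply this to the $O(4^n)$ fields $h^{z,i}$ with $i\le n$ and $z\in2^{-i}\Z^2\cap B_{R+1}$. A union bound gives (a).

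For fixed $z$, the increments in (b) are i.i.d.\ centered Gaussians, and $\Var H_i(z)\le n\log2+O(1)$. Union bounds give (b) on $4^{-n}\Z^2$, and (c) on $2^{-n}\Z^2$ with a slightly smaller $q$. Part (a) extends both bounds to all $z$.
\end{proof}

We use three facts from~\cite[Lemma 3.8, Proposition 3.1 and Proposition 3.18]{DFGPS}.
\begin{enumerate}[(D1)]
\item $D$ is a.s.\ boundedly compact. In particular, geodesics exist and $D(u,\partial B_R)\to\infty$ as $R\to\infty$.
\item Consider two disjoint continua, neither a single point, in a connected open set $U$. The infimum of the $D$-lengths of paths in $U$ joining them has finite positive and negative moments of all orders.
\item For $\chi\in(0,\xi(Q-2))$ and $R>0$ there is $c>0$ such that, with probability $1-O(2^{-cn})$, we have $D(u,v)\le|u-v|^\chi$ for all $u,v\in B_R$ with $|u-v|\le2^{-n}$.
\end{enumerate}
A circuit in an annulus can be made from finitely many crossings as in (D2). So (D2), \eqref{eq:scale} and the Borel--Cantelli lemma show that a.s., for all $R,\ep>0$, all large $n$ and all $z\in2^{-n}\Z^2\cap B_R$,
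\begin{equation}\label{eq:reg}
\Acr(z,2^{-n};D)\ge2^{-(\xi Q+\ep)n}e^{\xi H_n(z)},\qquad
\Cir(z,2^{-n};D)\le2^{-(\xi Q-\ep)n}e^{\xi H_n(z)} .
\end{equation}

Suppose that a $\dd$-geodesic $P$ meets $B_r(z)$ and has both endpoints outside $B_{3r}(z)$. It meets every circuit in $\An_{2r,3r}(z)$ both before its first visit to $B_{2r}(z)$ and after its last one. The time between these two visits is therefore at most $\Cir(z,r;\dd)$. Hence
\begin{equation}\label{eq:mass}
\mu_P(B_{2r}(z))\le\Cir(z,r;\dd),\qquad \mu_P(B_{2r}(z)\setminus B_r(z))\ge\Acr(z,r;\dd).
\end{equation}

\subsection{Strong confluence of geodesics}

Two fixed points are a.s.\ joined by a unique geodesic~\cite[Theorem 1.2]{MQ}. We call a geodesic \emph{rational} if its endpoints are in $\mathbb Q^2$. Convergence of geodesics means uniform convergence after linear reparameterization.

\begin{thm}[{\cite[Theorem 2 and Propositions 5, 6]{BK}}]\label{thm:conf}
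Almost surely, the following hold for every $D$-geodesic $P:[0,T]\to\C$ and all $0<a<b<T$.
\begin{enumerate}[(S1)]
\item If $D$-geodesics $P_k$ converge to $P$, then $P_k$ contains $P([a,b])$ for all large $k$.
\item $P|_{[a,b]}$ is the only geodesic between its endpoints, and it is contained in a rational geodesic.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:highway}
Almost surely, the following hold.
\begin{enumerate}[(a)]
\item For each compact $K$ and $s>0$, there is a finite family of geodesics such that every geodesic of length $s$ started in $K$ contains a member of the family.
\item For each geodesic $P:[0,T]\to\C$ and all but countably many $t\in(0,T)$, every geodesic which has $P(t)$ as an interior point coincides with $P$ near this point.
\end{enumerate}
\end{lem}
\begin{proof}
The geodesics in (a) form a compact set. By (S1), each such $P$ has a neighborhood all of whose members contain $P([s/3,2s/3])$. This proves (a).

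For a rational geodesic $P'$, the set $\{t\in(0,T):P(t)\in P'\}$ is an interval, by (S2). Discard the endpoints of these countably many intervals. Near an interior point, every geodesic is part of a rational one, so the remaining times satisfy (b).
\end{proof}

\subsection{Iterating events for the GFF}

\begin{lem}\label{lem:annuli}
For each $\ep>0$ there is $\eta>0$ with the following property. Let $G_1,\dots,G_J$ be events determined by $h|_{\An_{1/2,4}}$, each of probability at least $1-\eta$. With probability at least $1-C_{R,\ep}2^{-J}$, for each $z\in2^{-J}\Z^2\cap B_R$ there are at most $\ep J$ indices $j\le J$ with $h^{z,j}\notin G_j$.
\end{lem}
\begin{proof}
Fix $z$ and a residue class of $j$ modulo $4$. The corresponding annuli are concentric and disjoint. For such annuli, \cite[Lemma 3.1]{GMlocal} (see also~\cite[Lemma 2.11]{GMconf}) shows that the probability that a given positive fraction of the events fail decays exponentially in $J$, at a rate which is arbitrarily large if $\eta$ is small. Take a union bound over $z$ and the four classes.
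\end{proof}

\begin{lem}\label{lem:disks}
Let $E$ be an event determined by $h|_{B_5}$, with $\PP[E]\ge1-\eta$. Call a level-$j$ square $b$ \emph{bad} for $E$ if $h^{z_b,j}\notin E$. Then $K$ given level-$j$ squares are all bad with probability at most $\eta^{K/200}$.
\end{lem}
\begin{proof}
Choose at least $K/100$ of the squares for which the disks $U_i=B_{5\cdot2^{-j}}(z_{b_i})$ are disjoint. Let $\phi_i$ be mean-zero test functions supported in $U_i$, and put $\sigma_i^2=\Var(h,\phi_i)$. Recall that $\sigma_i$ is the norm of $\phi_i$ dual to the Dirichlet norm $\|\cdot\|_\nabla$. If $f|_{U_i}$ is extended to $\C$ by inversion in $\partial U_i$, its Dirichlet energy doubles. Hence
\[
\sum_i\int f\phi_i\le\sqrt2\sum_i\sigma_i\|f|_{U_i}\|_\nabla\le\sqrt2\Big(\sum_i\sigma_i^2\Big)^{1/2}\|f\|_\nabla ,
\]
and so $\Var\sum_i(h,\phi_i)\le2\sum_i\sigma_i^2$.

By~\cite[Theorem 1]{CDP}, if the joint covariance matrix of centered Gaussian vectors $X_i$ is at most twice its block diagonal part, then $\E\prod_iF_i(X_i)\le\prod_i(\E F_i(X_i)^2)^{1/2}$ for non-negative $F_i$. Apply this to indicator functions, after approximating each event by one which depends on finitely many mean-zero test functions.
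\end{proof}

\subsection{Joining circuits}

Two bounded Jordan domains with disjoint boundaries are nested or disjoint. Consequently, \emph{if finitely many such domains have a connected union, then the boundaries of those which are maximal under inclusion have a connected union}.

\begin{lem}\label{lem:cover}
Let $\dd,\dd'$ be continuous length metrics and let $P$ be a path from $u$ to $v$. Suppose that $P$ is covered by finitely many balls $B_r(z)$, each with $r\le r_0$ and $\Cir(z,r;\dd')\le K\Acr(z,r;\dd)$. Then there are points $u',v'$ within Euclidean distance $10r_0$ of $u,v$, respectively, such that $\dd'(u',v')\le2K\len(P;\dd)$.
\end{lem}
\begin{proof}
Let $t_0=0$. Given $t_l$, choose one of the balls $B_r(z)$ containing $P(t_l)$, and let $t_{l+1}$ be the next exit time of $B_{2r}(z)$. Let $t_m$ be the last of these times which exists, so that $|P(t_m)-v|\le4r_0$. If $m=0$, take $u'=v'=u$. Otherwise, each piece $P|_{[t_l,t_{l+1}]}$ crosses its annulus $\An_{r,2r}(z)$. It is therefore surrounded by a Jordan curve of diameter at most $6r_0$, whose $\dd'$-length is at most $2K$ times the $\dd$-length of the piece. The maximal curves have a connected union, which comes within $6r_0$ of both $u$ and $P(t_m)$.
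\end{proof}

\section{Stability of the metric under a small tilt}\label{sec:stab}

We say that $(\delta,n)$ is \emph{$\tau$-close} if there is a constant $a>0$ such that
\[
\PP\Big[\sup_{u,v\in\ol{B_5}}|a^{-1}D^{\delta,n}(u,v)-D(u,v)|\le\tau\Big]\ge1-\tau .
\]
In this case we fix such a constant $a(\delta,n)$. For each fixed $n$, (D1) shows that $D^{\delta,n}\to D$ locally uniformly as $\delta\to0$. In particular, we may and do take $a(\delta,0)=1$ for small $\delta$.

\begin{prop}\label{prop:stab}
For each $\tau>0$ there is $\delta_0>0$ such that $(\delta,n)$ is $\tau$-close for all $|\delta|\le\delta_0$ and all $n\ge0$.
\end{prop}

\subsection{Outline and setup}

We argue by contradiction and look at the first $n$ for which closeness fails. By~\eqref{eq:scale}, the tilted metric is then under control at all smaller spatial scales. This gives a subsequential limit as $\delta\to0$. We show that the limit is a weak LQG metric, so that Theorem~\ref{thm:uniq} forces it to be a multiple of $D$.

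\begin{lem}\label{lem:close}
For all $\eta,\zeta>0$ there are $\Lambda>1$ and $\tau_0>0$ such that the following hold when $\tau,|\delta|\le\tau_0$ and $(\delta,n)$ is $\tau$-close.
\begin{enumerate}[(a)]
\item Let $G^{\delta,n}$ be the event that $\Acr(0,1;\dd)\ge\Lambda^{-1}$ and $\Cir(0,1;\dd)\le\Lambda$, both for $\dd=D$ and for $\dd=D^{\delta,n}/a(\delta,n)$. Then $\PP[G^{\delta,n}]\ge1-\eta$. If $n\ge2$, this event is determined by $h|_{\An_{1/2,4}}$.
\item If $(\delta,n-1)$ is also $\tau$-close, then $2^{-\zeta}\le a(\delta,n)/a(\delta,n-1)\le2^\zeta$.
\end{enumerate}
\end{lem}
\begin{proof}
Under uniform convergence on $\ol{B_5}^2$ of length metrics to $D$, the quantity $\Acr(0,1;\cdot)$ is continuous and $\Cir(0,1;\cdot)$ is upper semicontinuous. To see the latter, join finitely many closely spaced points of a circuit by nearly shortest paths for the approximating metric. Choosing $\Lambda$ large and then $\tau_0$ small gives the probability bound in (a). The measurability statement follows from locality.

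By~\eqref{eq:scale}, the ratio $D^{\delta,n}(0,\frac12)/D(0,\frac12)$ equals $e^{\delta H_1(0)}$ times a copy of $D^{\delta,n-1}(0,1)/D(0,1)$. For small $\tau_0$, with positive probability these three quantities are simultaneously within a factor $2^{\zeta/3}$ of $a(\delta,n)$, $1$ and $a(\delta,n-1)$. This proves (b).
\end{proof}

Fix $q\in(2,Q)$ and put $\chi=\xi(Q-q)/2$. Choose $\zeta\in(0,1/10)$ so small that
\begin{equation}\label{eq:zeta}
8\zeta\le\chi\qquad\text{and}\qquad\xi Q(1-2\zeta)-(\xi+\zeta)q-5\zeta\ge\chi .
\end{equation}
Let $\eta<1/4$ be given by Lemma~\ref{lem:annuli} with $\ep=\zeta$, and let $\Lambda,\tau_0$ be given by Lemma~\ref{lem:close}.

It suffices to prove Proposition~\ref{prop:stab} for $\tau\le\tau_0$. \emph{For the rest of this section we suppose that it fails for such a $\tau$.} Then there are $\delta_k\to0$ and minimal integers $n_k$ for which $(\delta_k,n_k)$ is not $\tau$-close. Necessarily $n_k\to\infty$. Discarding finitely many terms, we assume that $|\delta_k|\le\zeta\wedge\tau_0$, that $a(\delta_k,0)=1$, and that $n_k$ is large. Put
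\[
\dd_k:=\frac{D^{\delta_k,n_k}}{a(\delta_k,n_k-1)},\qquad
\kappa_{k,j}:=\frac{a(\delta_k,n_k-j)}{a(\delta_k,n_k-1)}\in[2^{-\zeta j},2^{\zeta j}]\quad(1\le j\le n_k).
\]
For $1\le j\le n_k-2$, call $j$ \emph{good at $z$} if $h^{z,j}\in G^{\delta_k,n_k-j}$. In this case, with $s=2^{-\xi Qj}e^{\xi H_j(z)}$ and $s'=\kappa_{k,j}e^{\delta_kH_j(z)}s$, the relation~\eqref{eq:scale} gives
\begin{equation}\label{eq:good}
\begin{aligned}
\Acr(z,2^{-j};D)&\ge s/\Lambda,&\Cir(z,2^{-j};D)&\le\Lambda s,\\
\Acr(z,2^{-j};\dd_k)&\ge s'/\Lambda,&\Cir(z,2^{-j};\dd_k)&\le\Lambda s'.
\end{aligned}
\end{equation}

\subsection{Extracting a limit}

\begin{lem}\label{lem:modulus}
For each $R$ there are $C,c>0$ such that for all $k$ and all $J\ge1$, with probability at least $1-C2^{-cJ}$,
\[
\omega_k(J):=\sup\{\dd_k(u,v):u,v\in\ol{B_R},\ |u-v|\le2^{-J}\}\le C2^{-\chi J}.
\]
\end{lem}
\begin{proof}
Write $n=n_k$. We may assume that $J$ is large.

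\medskip\noindent\textit{Step 1: the case $J\ge n/2$.} By (D2), (D3) and Lemma~\ref{lem:circ}(c), the following holds with the required probability. Points $u,v$ as in the statement are joined by a path in $B_{R+1}$ of $D$-length at most $2^{-2\chi J}$, and $|H_n|\le6J\log2$ on $B_{R+1}$. Since $a(\delta_k,n-1)\ge2^{-2\zeta J}$, we get $\dd_k(u,v)\le2^{(8\zeta-2\chi)J}\le2^{-\chi J}$.

\medskip\noindent\textit{Step 2: the case $J<n/2$.} For $J\le I\le n-2$, put $\rho_I=2^{-(1-2\zeta)I}$. By Lemmas~\ref{lem:annuli} and~\ref{lem:circ}(c), the following holds with the required probability for all such $I$. Each $z\in2^{-I}\Z^2\cap B_{R+1}$ has a good scale $j\in[(1-2\zeta)I,I]$, and $|H_j(z)|\le qI\log2$. By~\eqref{eq:good} and~\eqref{eq:zeta}, the ball $B_{2\cdot2^{-I}}(z)$ is then surrounded by a Jordan curve of diameter at most $6\rho_I$ and $\dd_k$-length at most $2\Lambda2^{-(\chi+4\zeta)I}$.

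For $u\in\ol{B_R}$, consider the $O(2^{4\zeta I})$ curves attached to the grid points in $B_{50\rho_I}(u)$, and let $\Gamma_I(u)$ be the union of the maximal ones. This set is connected. It has total $\dd_k$-length $O(2^{-\chi I})$ and Euclidean diameter at least $50\rho_I$. Every point of $B_{2\rho_I}(u)$ is surrounded by one of its curves.

We claim that $\Gamma_I(u)$ meets $\Gamma_{I+1}(u)$. Each contains a curve surrounding $u$. If the two curves are disjoint then they are nested, and the set containing the inner curve is too large to fit inside the outer one. For the same reason, $\Gamma_J(u)$ meets $\Gamma_J(v)$ when $|u-v|\le2^{-J}$. Finally, $u$ is within Euclidean distance $6\rho_{n-2}\le2^{-\lceil n/2\rceil}$ of $\Gamma_{n-2}(u)$, and Step 1 applies to this last gap. Summing over $I$ proves the lemma.
\end{proof}

For a length metric $\dd$ and $u,v\in\ol{B_R}$, write $\dd^{[R]}(u,v):=\dd(u,v)\wedge\dd(u,\partial B_R)$. This depends only on lengths of paths in $\ol{B_R}$. We need a limit which is a function of $h$, and we obtain one by a compactness argument on Gaussian space, in the spirit of~\cite{DMN}.

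\begin{lem}\label{lem:conv}
Along a deterministic subsequence, a.s.\ $\dd_k^{[R]}$ converges uniformly on $\ol{B_R}^2$ for each integer $R$.
\end{lem}
\begin{proof}
Fix $u,v\in B_R$ and $L>0$, and let $F_k=\dd_k^{[R]}(u,v)\wedge L$. By Lemma~\ref{lem:modulus} and a diagonal argument, it suffices to show that $(F_k)$ is precompact in $L^2$.

Write $h=\sum_iX_ie_i$, where the $X_i$ are i.i.d.\ standard Gaussians and the $e_i$ are smooth functions forming an orthonormal basis of the Cameron--Martin space. Let $\sigma_j$ be the uniform probability measure on $\partial B_{2^{-j}}$. Let $\nu$ be the length measure of a geodesic in $\ol{B_R}$ attaining $F_k$, with $\nu=0$ if $F_k=L$. Put $\nu'=\xi\nu+\delta_k\,\nu*\sigma_{n_k}$.

By Weyl scaling, $F_k$ is Lipschitz in each $X_i$, uniformly in $k$. When $X_i$ is varied, the length of our fixed geodesic remains an upper bound for $F_k$, with equality at the original value. Hence a.s.\ $\partial_iF_k=\int e_i\,d\nu'$. The Gaussian Poincar\'e inequality gives
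\begin{equation}\label{eq:poinc}
\E\big(F_k-\E[F_k\,|\,X_1,\dots,X_m]\big)^2\le\E\sum_{i>m}\Big(\int e_i\,d\nu'\Big)^2 .
\end{equation}

Split $e_i$ as $(e_i-e_i*\sigma_J)+e_i*\sigma_J$. The sum $\sum_i(\int(e_i-e_i*\sigma_J)\,d\nu')^2$ is the logarithmic energy of $\nu'-\nu'*\sigma_J$. The Fourier transform $\phi$ of $\sigma_J$ takes values in $[-1,1]$, so $(1-\phi)^2\le2(1-\phi)$. Also, $-\log|x|$ minus its convolution with $\sigma_J$ equals $\log_+(2^{-J}/|x|)$. The energy is therefore at most
\[
2(\xi+\zeta)^2\iint\log_+\frac{2^{-J}}{|x-y|}\,d\nu(x)\,d\nu(y)\le CL\sum_{j\ge J}\big(L\wedge\omega_k(j-1)\big).
\]
Here we used that a geodesic spends in any set a time at most the diameter of that set. By Lemma~\ref{lem:modulus}, the expectation of the right side tends to $0$ as $J\to\infty$, uniformly in $k$.

The other part contributes at most $CL^2\sup_{z\in\ol{B_{R+1}}}\sum_{i>m}(e_i*\sigma_J)(z)^2$. For fixed $J$ this tends to $0$ as $m\to\infty$ by Dini's theorem, since the full sum is the continuous function $\Var H_J(z)$.

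Thus~\eqref{eq:poinc} tends to $0$ as $m\to\infty$, uniformly in $k$. For fixed $m$, the conditional expectations are uniformly bounded and uniformly Lipschitz functions on $\mathbb R^m$, so they are precompact in $L^2$.
\end{proof}

\subsection{Identifying the limit}

We pass to the subsequence of Lemma~\ref{lem:conv}. We also arrange that $\kappa_{k,j}\to\kappa_j$ for each $j$.

\begin{lem}\label{lem:bilip}
Almost surely, $\dd_k$ converges locally uniformly to a length metric $\wt D$ with $C^{-1}D\le\wt D\le CD$, for a deterministic constant $C$.
\end{lem}
\begin{proof}
For $J\in4\mathbb N$, let $K_J$ be a median of the numbers $\kappa_j$, $J/2<j\le J$. Fix $R\ge3$. By Lemma~\ref{lem:annuli}, for each large $k$ it holds with probability $1-O(2^{-J})$ that each $z\in2^{-J}\Z^2\cap B_{R+1}$ has a good scale $j\in(J/2,J]$ with $\kappa_j\le K_J$, and also one with $\kappa_j\ge K_J$. For fixed $J$, the factors $e^{\delta_kH_j(z)}$ tend to $1$ as $k\to\infty$.

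By~\eqref{eq:good} and Lemma~\ref{lem:cover}, the following therefore holds with probability $1-O(2^{-J})-o_k(1)$. For each path $P$ in $\ol{B_R}$ there are pairs $(u',v')$ and $(u'',v'')$, within $10\cdot2^{-J/2}$ of its endpoints, such that
\begin{equation}\label{eq:twosided}
\dd_k(u',v')\le4\Lambda^2K_J\len(P;D),\qquad D(u'',v'')\le4\Lambda^2K_J^{-1}\len(P;\dd_k).
\end{equation}

Apply the second inequality to a $\dd_k$-shortest crossing of $\An_{1,2}$, whose length is tight in $k$ by Lemma~\ref{lem:modulus}. This shows that $K_J$ is bounded above as $J\to\infty$. Apply the first inequality to a $D$-shortest path from $0$ to $\partial B_2$. By~\eqref{eq:good} with $j=1$, we have $\Acr(0,\frac12;\dd_k)\ge c$ with probability at least $1/2$, for some $c>0$ independent of $k$. This shows that $K_J$ is bounded away from $0$.

Now send $k\to\infty$ and then $J\to\infty$ in~\eqref{eq:twosided}, using Lemma~\ref{lem:modulus} to move the endpoints. We obtain $C^{-1}D^{[R]}\le\lim_k\dd_k^{[R]}\le CD^{[R]}$, with $C$ independent of $R$. By (D1), the truncation has no effect on a given compact set once $R$ is large. This gives the convergence and the bounds. The limit is boundedly compact and has midpoints, so it is a length metric.
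\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
We extend $\wt D$ to a weak LQG metric. For $g=h+f$ with $f$ continuous, define $\dd_k[g]$ by the same formula as $\dd_k$, with $g$ in place of $h$. Then $\dd_k[g]=e^{f_k}\cdot\dd_k$, where $f_k=\xi f+\delta_kf*\sigma_{n_k}$ converges to $\xi f$ locally uniformly. It follows that a.s., for all $f$ and $R$,
\begin{equation}\label{eq:weyl-limit}
\dd_k[g]^{[R]}\to(e^{\xi f}\cdot\wt D)^{[R]} .
\end{equation}
Indeed, cut a nearly optimal path for either side each time it has moved a small fixed Euclidean distance. The number of pieces stays bounded as $k\to\infty$, the function $f$ is nearly constant near each piece, and Lemma~\ref{lem:bilip} applies to the endpoints of each piece. (Compare~\cite[Lemma 2.12]{DFGPS}.)

For a distribution $g$, let $\wt D_g$ be the length metric determined by the local distances $\lim_R\lim_k\dd_k[g]^{[R]}$. If this does not define a continuous length metric, let $\wt D_g$ be the Euclidean metric. By~\eqref{eq:weyl-limit}, a.s.\ $\wt D_{h+f}=e^{\xi f}\cdot\wt D$ for all continuous $f$. This gives Axioms I and III.

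If $\ol V\subset U$ is compact, then for large $k$ the function $\dd_k[g](u,v)\wedge\dd_k[g](u,\partial V)$ on $V^2$ is determined by $g|_U$. Its limit determines the $\wt D_g$-lengths of paths in $V$, which gives Axiom II. Axiom IV holds for each $\dd_k[\cdot]$ and passes to the limit. Axiom V holds with $\mathfrak c_r=r^{\xi Q}$ by the bounds of Lemma~\ref{lem:bilip}.

By Theorem~\ref{thm:uniq}, $\wt D=cD$ for a deterministic $c>0$. So $(\delta_k,n_k)$ is $\tau$-close for large $k$, with the constant $c\,a(\delta_k,n_k-1)$. This contradicts the choice of $n_k$.
\end{proof}

\section{A zero-one law along geodesics}\label{sec:zo}

Given integers $1\le m_1<m_2<\cdots$, define the averaged thickness
\begin{equation}\label{eq:Phi}
\Phi^{(J)}(z):=\frac1J\sum_{i=1}^J\frac{H_{m_i}(z)-H_0(z)}{m_i\log2}.
\end{equation}
The goal of this section is the following statement about the untilted metric.

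\begin{prop}\label{prop:alpha}
There are a deterministic sequence $(m_i)$ and a deterministic $\alpha\in[-2,2]$ such that a.s., for each $R$,
\[
\lim_{J\to\infty}\ \sup_P\int|\Phi^{(J)}-\alpha|\,d\mu_P=0,
\]
where the supremum is over all $D$-geodesics in $\ol{B_R}$.
\end{prop}

For now, fix any sequence $(m_i)$ and any $a_0\in\mathbb R$, and let $\cA=\cA(h):=\{z:\limsup_J\Phi^{(J)}(z)>a_0\}$. For open $U$, the set $\cA\cap U$ is determined by $h|_U$. We have $\cA(h+f)=\cA(h)$ for continuous $f$. By Lemma~\ref{lem:circ}(a), we also have $\cA(h^{z,j})=2^j(\cA(h)-z)$. We say that $P$ \emph{charges} a set if $\mu_P$ gives it positive mass.

\begin{prop}\label{prop:zo}
If with positive probability some geodesic charges $\cA$, then a.s.\ no geodesic charges $\C\setminus\cA$.
\end{prop}

We assume the hypothesis of Proposition~\ref{prop:zo} until its proof is complete. We first show that a geodesic can be forced to charge $\cA$ by a local change of the field. A counting argument then shows that every geodesic charges $\cA$, and the Lebesgue density theorem finishes the proof.

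\subsection{Rerouting a geodesic}

The event that $B_{2^{-j}}$ contains a geodesic charging $\cA$ is decreasing in $j\in\Z$, and its probability does not depend on $j$. It is determined by $h|_{B_{2^{-j}}}$, since we may take the geodesic as short as we like. The germ $\sigma$-algebra of $h$ at $0$ is trivial, so this event has probability one. By translation invariance,
\begin{equation}\label{eq:dense}
\text{a.s., every non-empty open set contains a geodesic which charges $\cA$.}
\end{equation}

Fix smooth functions $f_1,f_2,\ldots\le0$, compactly supported in $B_3$, with the following property. Whenever $K\subset O\subset B_3$ with $K$ compact and $O$ open, and $M>0$, some $f_i$ is supported in $O$ and is at most $-M$ on $K$.

We need an event which depends on the field locally but applies to geodesics with distant endpoints. Call a boundedly compact continuous length metric $\dd$ an \emph{extension} if paths in $B_4$ have the same length for $\dd$ as for $D$. Let $E_m$ be the event that the following is true. For every extension $\dd$, and all $x,y\notin B_4$ joined by a unique $\dd$-geodesic $P$ which meets $\ol{B_2}$, there is $i\le m$ such that every $(e^{\xi f_i}\cdot\dd)$-geodesic $P'$ from $x$ to $y$ satisfies
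\begin{equation}\label{eq:reroute}
P'\text{ charges }\cA\cap B_4\qquad\text{and}\qquad P'\setminus P\subset B_4 .
\end{equation}
By construction, $E_m$ is determined by $h|_{B_4}$.

\begin{lem}\label{lem:reroute}
$\PP[E_m]\to1$ as $m\to\infty$.
\end{lem}
\begin{proof}
Choose $s>0$ with $10s<D(\ol{B_2},\partial B_3)\wedge D(\ol{B_3},\partial B_4)$. For distances and geodesics of length at most $10s$ from a point of $B_3$, every extension agrees with $D$. By Lemma~\ref{lem:highway}(a), there is a finite family of geodesics, lying within $D$-distance $s$ of $\ol{B_2}$, such that every $P$ as in the definition of $E_m$ contains one of them.

Let $W:[0,T]\to\C$ be in this family. It suffices to find one function $f=f_i$ such that~\eqref{eq:reroute} holds for all $\dd,x,y$ for which $P\supset W$. Exchanging $x$ and $y$ if necessary, we assume that $P$ traverses $W$ in its given direction. Let $t$ be a time as in Lemma~\ref{lem:highway}(b), and choose $c\in(0,s)$ with $[t-c,t+c]\subset(0,T)$.

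\medskip\noindent\textit{Step 1: a merging radius.} We claim that there is $\rho\in(0,c)$ with the following property. If $S$ is a geodesic of length $c$ from $w$ to $u$, and
\begin{equation}\label{eq:merge}
D(u,W(t))\le\rho,\qquad D(w,W(t+c))\vee D(w,W(t-c))\ge2c-\rho,
\end{equation}
then $S$ meets $W$. Otherwise, counterexamples $S_k$ with $\rho\to0$ have a subsequential limit $S_\infty$ which ends at $W(t)$. Its concatenation with $W([t,t+c])$ or with $W([t-c,t])$ is a geodesic having $W(t)$ as an interior point. By the choice of $t$, the paths $S_\infty$ and $W$ share a non-trivial arc. By (S1), $S_k$ then meets $W$ for large $k$, a contradiction.

\medskip\noindent\textit{Step 2: construction of $f$.} Let $\ell=\rho/2$. Let $N_1$ and $N_2$ be the open $D$-neighborhoods of radius $\ell/10$ of $W([t-\ell,t])$ and $W([t,t+\ell])$. Both lie in the closed $D$-ball $V\subset B_3$ of radius $\rho$ about $W(t)$. Choose a closed Euclidean disk $B\subset N_1\cap N_2$ centered at $W(t)$ and not containing $W(t\pm\ell)$. By~\eqref{eq:dense}, its interior contains a geodesic $\sigma$ which charges $\cA$.

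Follow $W$ forward from time $t-\ell$, and backward from time $t+\ell$, until each path first hits $B$. Every arc in the plane is tame, so the two hitting points can be joined by a simple arc which contains $\sigma$ and otherwise runs in the interior of $B$. Together the three arcs form a simple arc $\Gamma$ from $W(t-\ell)$ to $W(t+\ell)$. We orient $\sigma$ along $\Gamma$.

Take a short interval $[a,b]$, with $b-a<\ell/4$, around an interior density point of $\sigma^{-1}(\cA)$. Then $\sigma|_{[a,b]}$ charges $\cA$. Let $K_1\subset N_1$ and $K_2\subset N_2$ be the two components of $\Gamma\setminus\sigma((a,b))$. Since $\Gamma$ is simple, if $b-a$ is small then every pair in $K_1\times K_2$ at distance at most $b-a$ lies on $\sigma$, and hence equals $(\sigma(a),\sigma(b))$. By (S2), $\sigma|_{[a,b]}$ is thus the only shortest path from $K_1$ to $K_2$.

Let $O_1,O_2$ be the open $D$-neighborhoods of $K_1,K_2$ of radius $\kappa<\ell/10$. For small $\kappa$ their closures are disjoint and lie in $N_1,N_2$. By compactness and (S1), for small $\kappa$ we also have that
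\begin{equation}\label{eq:forced}
\text{every geodesic from $\ol{O_1}$ to $\ol{O_2}$ of length at most $b-a+4\kappa$ charges $\cA$.}
\end{equation}
Choose $f=f_i$ supported in $O_1\cup O_2$, and so negative on a neighborhood of $K_1\cup K_2$ that any two points of $K_l$ are joined in $O_l$ by a path of $(e^{\xi f}\cdot D)$-length at most $\kappa$, for $l=1,2$. None of these choices depends on $\dd,x,y$.

\medskip\noindent\textit{Step 3: the new geodesic charges $\cA$.} Since $f\le0$, a segment of $P'$ on which $f$ vanishes is a $\dd$-geodesic. Let $L=\dd(x,y)$. Going along $P$ to $W(t-\ell)$, then through $O_1$, $\sigma([a,b])$ and $O_2$, and then along $P$ from $W(t+\ell)$, we see that $P'$ has length at most
\[L-2\ell+(b-a)+2\kappa<L-\tfrac65\ell .\]
On the other hand, $\dd(x,N_1)\ge\dd(x,W(t))-\frac{11}{10}\ell$ and $\dd(N_1,y)\ge\dd(W(t),y)-\frac1{10}\ell$. So a path from $x$ to $y$ which avoids $\ol{O_2}$ has $(e^{\xi f}\cdot\dd)$-length at least $L-\frac65\ell$. The same holds for a path which avoids $\ol{O_1}$.

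Hence $P'$ meets both sets, and it contains a segment between them on which $f$ vanishes. The endpoints of this segment are at $(e^{\xi f}\cdot\dd)$-distance at most $b-a+4\kappa$. So the segment is a $D$-geodesic in $B_4$, and it charges $\cA$ by~\eqref{eq:forced}.

\medskip\noindent\textit{Step 4: the change is local.} Let $u$ be the first point of $P'$ in $V$. The part of $P'$ from $x$ to $u$ is a $\dd$-geodesic. Let $S$ be its final segment of length $c$, started from $w$. Then $\dd(x,w)\le\dd(x,W(t))+\rho-c$, so
\[
\dd(w,W(t+c))\ge\dd(x,W(t+c))-\dd(x,w)\ge2c-\rho .
\]
By Step 1, $S$ meets $W\subset P$. Since $P$ is unique, $P'$ coincides with $P$ from $x$ up to the meeting point. The same argument applies from $y$. Between its first and last visits to $V$, the path $P'$ stays in $B_4$, because leaving $B_4$ would cost more than the diameter of $V$. Therefore $P'\setminus P\subset B_4$.
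\end{proof}

\subsection{Proofs of Propositions~\ref{prop:zo} and~\ref{prop:alpha}}

\begin{proof}[Proof of Proposition~\ref{prop:zo}]
\textit{Step 1: every geodesic charges $\cA$.} Fix distinct $x,y\in\mathbb Q^2$, an open disk $U$ with $x,y\notin\ol U$, and $\rho>0$. Let $P$ be the geodesic from $x$ to $y$. Let $\mathcal N$ be the event that $P$ does not charge $\cA\cap U$, but has a segment of diameter at least $\rho$ in $U$, at distance at least $\rho$ from $\partial U$. We show that $\PP[\mathcal N]=0$.

Choose $m$ and then $M$ so that the event
\[E:=E_m\cap\{|(h,f_i)_\nabla|\le M\text{ for all }i\le m\}\]
has probability at least $1-16^{-200}$. It is determined by $h|_{B_4}$. By Lemma~\ref{lem:disks} and a union bound, with probability tending to $1$ there is no self-avoiding chain of $n^2$ touching level-$n$ squares which starts in $U$ and consists of squares bad for $E$. If this is so, $\mathcal N$ occurs, and $n$ is large, then $P$ meets at least $n$ level-$n$ squares $b$ which are not bad and satisfy $U_b:=B_{4\cdot2^{-n}}(z_b)\subset U$.

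Let $F_b$ be the event that the restriction of $\mu_P$ to $\cA\cap U$ is non-zero and is carried by $U_b$. Only a bounded number of these events can occur together, so $\sum_b\PP[F_b]\le C$. Put $f_{b,i}=f_i(2^n(\cdot-z_b))$, which has the same Dirichlet norm as $f_i$. For each of the $n$ squares above, \eqref{eq:reroute} gives $i\le m$ with $h+f_{b,i}\in F_b$. The event $F_b$ does not depend on the additive constant of the field, so the Cameron--Martin formula gives
\[
\PP\big[h+f_{b,i}\in F_b,\ |(h,f_{b,i})_\nabla|\le M\big]\le e^{M+\|f_i\|_\nabla^2/2}\,\PP[F_b].
\]
Summing over $b$ and $i$ yields $n(\PP[\mathcal N]-o(1))\le C'$, with $C'$ independent of $n$. Hence $\PP[\mathcal N]=0$.

Let $x,y,U,\rho$ range over countable dense families. Since geodesics are simple curves, a.s.\ every segment of every rational geodesic charges $\cA$. By (S2), so does every geodesic.

\medskip\noindent\textit{Step 2: positive density everywhere.} Let $G$ be the event that
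\begin{itemize}
\item $D(\partial B_{3/2},\partial\An_{1,2})>s$ and $\Cir(0,1;D)\le1/c$;
\item every geodesic $S$ of length $s$ started on $\partial B_{3/2}$ satisfies $\mu_S(\cA)\ge c$.
\end{itemize}
This event is determined by $h|_{\An_{1/2,4}}$. By Step 1 and Lemma~\ref{lem:highway}(a), its probability is as close to $1$ as we like if $s$ and then $c$ are small. By Lemma~\ref{lem:annuli} with $\ep=1/4$, we can therefore fix $s,c$ so that a.s.\ every point of $\C$ lies in arbitrarily small balls $B_{2^{-j}}(z)$ with $h^{z,j}\in G$.

Let $t$ be an interior time of a geodesic $P$, and take a small such ball containing $P(t)$. Let $I\ni t$ be the interval between the first and last visits of $P$ to $B_{2\cdot2^{-j}}(z)$. Then $|I|\le\Cir(z,2^{-j};D)$, and $P|_I$ crosses $\An_{2^{-j},2\cdot2^{-j}}(z)$. So $P^{-1}(\cA)$ occupies a fraction at least $c^2$ of $I$. The intervals $I$ shrink to $t$, so $t$ is not a density point of $P^{-1}(\C\setminus\cA)$. This set therefore has measure zero.
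\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:alpha}]
Let $g_m=(H_m-H_0)/(m\log2)$. By Lemma~\ref{lem:circ}(c), a.s.\ $\limsup_m\sup_{B_R}|g_m|\le2$ for each $R$. Sample $h$, then a pair of distinct rational points from a law which charges every pair, and then a point $z$ from the normalized length measure of the geodesic between them. Koml\'os' theorem~\cite{Kom} states that a bounded sequence in $L^1$ has a subsequence whose Ces\`aro means converge a.s. Apply it to $g_m(z)$ truncated to $[-3,3]$. We get $(m_i)$ such that a.s.\ $\Phi^{(J)}$ converges $\mu_P$-a.e.\ for every rational geodesic $P$. By (S2), the same holds for every geodesic.

By Proposition~\ref{prop:zo}, applied for all rational $a_0$, the limit is a deterministic constant $\alpha\in[-2,2]$. The functions $\Phi^{(J)}$ are a.s.\ bounded on $\ol{B_R}$ uniformly in $J$. So $\int|\Phi^{(J)}-\alpha|\,d\mu_P\to0$ for every $P$.

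Suppose the convergence were not uniform in $P$. Then there would be $J_k\to\infty$ and geodesics $P_k$ whose integrals are bounded below. Their lengths are then bounded below, so we may assume that $P_k$ converges to a geodesic $P$. By (S1), $\mu_{P_k}\to\mu_P$ in total variation, which is a contradiction.
\end{proof}

\section{The thickness of tilted geodesics}\label{sec:thick}

Let $\alpha$ and $\Phi^{(J)}$ be as in Proposition~\ref{prop:alpha}. For a geodesic $P$ and $\rho>0$, let $P^\rho$ be the set of points of $P$ at Euclidean distance at least $\rho$ from both endpoints. Both main theorems follow from the next estimate.

\begin{prop}\label{prop:thick}
There is a universal constant $C_1$ such that for each $\ep\in(0,1/10)$ there is $\delta_0>0$ with the following property. Let $|\delta|\le\delta_0$ and $R,\rho>0$. With probability $1-O(n^{-2})$, every $D^{\delta,n}$-geodesic $P$ in $B_R$ satisfies
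\[
\mu_P\Big\{z\in P^\rho:\Big|\frac{H_n(z)}{n\log2}-\alpha\Big|>C_1\ep\Big\}\le n^{-2}\mu_P(\C),
\]
where $\mu_P$ is its $D^{\delta,n}$-length measure.
\end{prop}

\subsection{Good squares and bad squares}

\begin{lem}\label{lem:goodsq}
For all $\eta,\eta'>0$ there are $\Phi=\Phi^{(J)}$ and $\delta_0>0$ such that, for $|\delta|\le\delta_0$ and $m\ge2$, the following event $E^{\delta,m}$ has probability at least $1-\eta$. Let $P$ be a path in $\ol{B_3}$ whose endpoints are at Euclidean distance at least $1$, and which is $D^{\delta,m}$-shortest among paths in $B_4$ with these endpoints. Then the average of $|\Phi-\alpha|$ along $P$, with respect to $D^{\delta,m}$-length, is at most $\eta'$.
\end{lem}

By locality, $E^{\delta,m}$ is determined by $h|_{B_5}$.

\begin{proof}
Choose $s>0$ so that with probability at least $1-\eta/3$, we have $D(u,v)>4s$ for all $u,v\in\ol{B_4}$ with $|u-v|\ge1$. By Proposition~\ref{prop:alpha}, choose $J$ so that with probability at least $1-\eta/3$, the average of $|\Phi-\alpha|$ is at most $\eta'/2$ along each $D$-geodesic in $\ol{B_3}$ with length in $[s,2s]$.

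Suppose both events occur. If length metrics converge uniformly to $D$ on $\ol{B_5}^2$, then their geodesics in $\ol{B_3}$ with lengths in $[s,2s]$ converge along subsequences to $D$-geodesics. Since $\Phi$ is continuous, there is a random $\tau_*\in(0,s)$ such that, for every length metric $\dd$ within $\tau_*$ of $D$ on $\ol{B_5}^2$, all these $\dd$-geodesics have average at most $\eta'$.

A path as in the statement, with $\dd$ in place of $D^{\delta,m}$, can be cut into pieces with lengths in $[s,2s]$. Each piece is a $\dd$-geodesic, since reaching $\partial B_4$ costs more than $3s$. Now apply Proposition~\ref{prop:stab} with $\tau$ so small that $\tau+\PP[\tau_*<\tau]\le\eta/3$.
\end{proof}

The event $E^{\delta,m}$ involves an uncontrolled number of scales, so Lemma~\ref{lem:annuli} does not apply to it. We use independence in space instead. The next lemma says that a measure which branches at a definite rate cannot concentrate on bad squares, even if the measure depends on the field.

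Fix $\theta\in(0,1)$ and $L\in\mathbb N$. Given a finite measure $\mu$, call a level-$j$ square $b$ \emph{light} if
\begin{equation}\label{eq:light}
\mu(b)\le\theta^{l/2}\mu(\wh{b_l})\qquad\text{for }0\le l\le L,
\end{equation}
where $b_l$ is the level-$(j-l)$ square containing $b$.

\begin{lem}\label{lem:sparse}
For all $\theta,\beta\in(0,1)$ there are $\eta,c>0$ such that the following is true for all $j$ and $L$. Let $E$ be determined by $h|_{B_5}$, with $\PP[E]\ge1-\eta$, and let $b_*$ be a level-$(j-L)$ square. With probability at least $1-2\exp(-c\theta^{-L/4})$, for every finite measure $\mu$, the level-$j$ squares in $b_*$ which are both light and bad for $E$ have total mass at most $\beta\mu(\wh{b_*})$.
\end{lem}
\begin{proof}
Let $c=\beta(1-\theta^{1/4})/49$. Start with the set of light bad squares in $b_*$ and prune it as follows. For $l=0,1,\dots,L$ in turn, and for each level-$(j-l)$ square $b\subset b_*$, delete all remaining squares in $b$ if their total mass is at most $c\theta^{l/4}\mu(\wh b)$. The total deleted mass is at most $49c\sum_l\theta^{l/4}\mu(\wh{b_*})\le\beta\mu(\wh{b_*})$. So it suffices to bound the probability that, for some $\mu$, a set of $K\ge1$ squares survives.

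By~\eqref{eq:light}, a level-$(j-l)$ square which contains a survivor contains at least $c\theta^{-l/4}$ of them. Hence $K\ge c\theta^{-L/4}$. Moreover, the survivors and their ancestors in $b_*$ form a rooted subtree of the $4$-ary tree with at most $C_2K$ vertices, where $C_2=c^{-1}(1-\theta^{1/4})^{-1}$. There are at most $16^m$ such subtrees with $m$ vertices. By Lemma~\ref{lem:disks}, the probability in question is at most
\[\sum_{K\ge c\theta^{-L/4}}16^{C_2K+1}\eta^{K/200}.\]
For small $\eta$, each term is at most $e^{-K}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:thick}}

\textit{Step 1: choice of constants.} Apply Lemma~\ref{lem:annuli} with $\ep^2$, and let $\Lambda$ be given by Lemma~\ref{lem:close} for the resulting $\eta$. Put
\[
\theta=1-\Lambda^{-2},\qquad p=4^{-2/\ep^2},\qquad\beta=p/98,\qquad\eta'=\beta\ep/2 .
\]
Now let $\eta$ be given by Lemma~\ref{lem:sparse}, and let $\Phi=\Phi^{(J)}$ and $\delta_0$ be given by Lemma~\ref{lem:goodsq}. By Proposition~\ref{prop:stab}, we may decrease $\delta_0$ so that Lemma~\ref{lem:close}(a) applies to all $(\delta,m)$ with $|\delta|\le\delta_0$. Let $L=\lceil\sqrt n\rceil$ and
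\[
\Phi_j:=\frac1J\sum_{i=1}^J\frac{H_{j+m_i}-H_j}{m_i\log2}.
\]

Call a scale $i\le n-2$ \emph{good at $z$} if $h^{z,i}\in G^{\delta,n-i}$. Call a level-$j$ square \emph{bad} if it is bad for $E^{\delta,n-j}$. With probability $1-O(n^{-2})$, the following hold.
\begin{itemize}
\item Each $z\in2^{-n}\Z^2\cap B_{R+1}$ has at most $\ep^2n$ scales in $[1,n-2]$ which are not good.
\item The conclusion of Lemma~\ref{lem:sparse} holds for all $j\in[\ep^2n,n-2]$ and all $b_*$ which meet $B_{R+1}$.
\item The bounds of Lemma~\ref{lem:circ} hold on $B_{R+1}$, with $n+m_J$ in place of $n$.
\end{itemize}
We work on this event and take $n$ large. Let $P$ be a $D^{\delta,n}$-geodesic in $B_R$, and let $\mu=\mu_P$. In Steps 2--4, the index $j$ ranges over $[\ep^2n,n-2]$.

\medskip\noindent\textit{Step 2: most scales are light.} For $w\in P^\rho$, let $z$ be a nearest point of $2^{-n}\Z^2$. Call $j$ \emph{regular for $w$} if, for every $1\le l\le L$, at least half of the scales in $[j-l,j)$ are good at $z$.

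There are at most $2\ep^2n$ irregular indices. Indeed, take the largest one, select an interval $[j-l,j)$ in which more than half of the scales are not good, and repeat with the largest irregular index which is at most $j-l$. The selected intervals are disjoint, so their total length is at most $2\ep^2n$. This length bounds the number of irregular indices.

If $i\ge\ep^2n-L$ is good at $z$, then~\eqref{eq:scale} and~\eqref{eq:mass} give
\[\mu(B_{2^{-i}}(z))\le\theta\,\mu(B_{2\cdot2^{-i}}(z)).\]
Let $r_j=2^{-j-L}$, and let $b$ be a level-$j$ square within distance $r_j$ of $w$. Then $b\subset B_{2\cdot2^{-j}}(z)$, and $B_{2\cdot2^{l-j}}(z)\subset\wh{b_l}$. Hence $b$ is light whenever $j$ is regular for $w$.

\medskip\noindent\textit{Step 3: an estimate at one scale.} Write $N(Y,r)$ for the Euclidean $r$-neighborhood of $Y$, and let
\[
Y_j:=\{w\in P^\rho:\ j\text{ is regular for }w,\ |\Phi_j(w)-\alpha|>\ep\}.
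\]
We claim that for every level-$(j-L)$ square $b_*$,
\begin{equation}\label{eq:onescale}
\mu(b_*\cap N(Y_j,r_j))\le2\beta\mu(\wh{b_*}).
\end{equation}
Every level-$j$ square meeting $N(Y_j,r_j)$ is light, so the bad ones contribute at most $\beta\mu(\wh{b_*})$.

For the remaining squares, cut $P$ into consecutive pieces, each ending when it first reaches distance $2^{-j}$ from its starting point. The final, incomplete piece misses $N(Y_j,r_j)$. A complete piece which meets a level-$j$ square $b\subset b_*$ lies in $B_{3\cdot2^{-j}}(z_b)\subset\wh{b_*}$. If $b$ is not bad, then by~\eqref{eq:scale} the average of $|\Phi_j-\alpha|$ along this piece is at most $\eta'$. By Lemma~\ref{lem:circ}(a), we have $|\Phi_j-\alpha|>\ep/2$ on $N(Y_j,r_j)$. By Markov's inequality, the squares which are not bad contribute at most $(2\eta'/\ep)\mu(\wh{b_*})=\beta\mu(\wh{b_*})$. This proves~\eqref{eq:onescale}.

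Summing over the squares $b_*$ which meet a given Borel set $Y$, we get
\begin{equation}\label{eq:iterate}
\mu(Y\cap N(Y_j,r_j))\le p\,\mu\big(N(Y,6\cdot2^{L-j})\big).
\end{equation}

\medskip\noindent\textit{Step 4: iterating over scales.} Let $j_1<\dots<j_m$ have gaps at least $3L$. Then $\sum_{i>l}6\cdot2^{L-j_i}\le r_{j_l}$ for each $l$. So we can apply~\eqref{eq:iterate} successively with $j=j_m,j_{m-1},\dots,j_1$, and we obtain
\[\mu(Y_{j_1}\cap\dots\cap Y_{j_m})\le p^m\mu(\C).\]
Each residue class modulo $3L$ contains at most $M=\lceil n/(3L)\rceil$ of our indices. A point which lies in more than $\ep^2n$ of the sets $Y_j$ lies in at least $\ep^2M/2$ of them within a single class. The mass of such points is therefore at most
\[
3L\,2^Mp^{\ep^2M/2}\mu(\C)=3L\,2^{-M}\mu(\C)\le n^{-2}\mu(\C).
\]

\medskip\noindent\textit{Step 5: conclusion.} Let $w$ be any other point of $P^\rho$. Then $|\Phi_j(w)-\alpha|\le\ep$ for all but at most $5\ep^2n$ indices $j\in[0,n-1]$. Each $\Phi_j\log2$ is a convex combination of increments $H_{l+1}-H_l$, with weights depending only on $l-j$. By Lemma~\ref{lem:circ}(b) and Jensen's inequality, $\sum_{j<n}\Phi_j(w)^2\le Cn$ for a universal $C$. The Cauchy--Schwarz inequality now gives $\sum_{j<n}|\Phi_j(w)-\alpha|\le C'\ep n$, with $C'$ universal. By telescoping and Lemma~\ref{lem:circ}(a),
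\[\sum_{j=0}^{n-1}\Phi_j(w)=\frac{H_n(w)}{\log2}+O(\sqrt n),\]
uniformly in $w$. The proposition follows with $C_1=C'+1$. \qed

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:dim}}

Since $\gamma\mapsto\xi$ is continuous and strictly increasing, we can define a function $\psi$ on an open interval by $\psi(\xi):=\xi Q$. Let $Z_n(\delta):=\Acr(0,1;D^{\delta,n})$.

\begin{lem}\label{lem:exponent}
If $\xi+\delta$ is in the domain of $\psi$, then a.s.
\[\lim_{n\to\infty}\frac{\log Z_n(\delta)}{n\log2}=\psi(\xi+\delta)-\psi(\xi).\]
\end{lem}
\begin{proof}
Let $D'$ be the LQG metric of the same field $h$ with parameter $\xi+\delta$, and let $t=\psi(\xi+\delta)-\psi(\xi)$. Apply~\eqref{eq:reg} to both $D$ and $D'$, and use Lemma~\ref{lem:circ}(a) to bound the oscillation of the tilt. Almost surely, for each $\ep>0$, all large $n$ and all $z\in2^{-n}\Z^2\cap B_4$,
\begin{align*}
\Cir(z,2^{-n};D')&\le2^{(-t+3\ep)n}\Acr(z,2^{-n};D^{\delta,n}),\\
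\Cir(z,2^{-n};D^{\delta,n})&\le2^{(t+3\ep)n}\Acr(z,2^{-n};D').
\end{align*}
Apply Lemma~\ref{lem:cover} first to a $D^{\delta,n}$-shortest crossing of $\An_{1,2}$, and then to a $D'$-shortest path from $0$ to $\partial B_3$. We get $c\,2^{(t-3\ep)n}\le Z_n(\delta)\le C\,2^{(t+3\ep)n}$ for large $n$, with random constants $c,C>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\gamma$, and let $\alpha$ be the corresponding constant from Proposition~\ref{prop:alpha}. Let $\Omega_n$ be the event that $|H_n|\le3n\log2$ on $B_3$, so that $\PP[\Omega_n]\to1$. On $\Omega_n$, the function $\psi_n(\delta):=\log Z_n(\delta)/(n\log2)$ is $3$-Lipschitz.

Let $P$ be a $D^{\delta,n}$-shortest crossing of $\An_{1,2}$. It is a $D^{\delta,n}$-geodesic, and $Z_n(\delta+s)\le\int e^{sH_n}\,d\mu_P$ for all $s$, with equality at $s=0$. So wherever $\psi_n$ is differentiable,
\begin{equation}\label{eq:deriv}
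\psi_n'(\delta)=\frac1{\mu_P(\C)}\int\frac{H_n}{n\log2}\,d\mu_P .
\end{equation}

Fix $\ep\in(0,1/10)$. The mass $\mu_P(P\setminus P^\rho)$ is at most the sum of the $D^{\delta,n}$-diameters of two Euclidean balls of radius $\rho$. By Proposition~\ref{prop:stab}, we can choose $\rho,\delta_0>0$ so that, for all $|\delta|\le\delta_0$ and all $n$, this mass is at most $\ep\mu_P(\C)$ with probability at least $1-\ep$. Decrease $\delta_0$ so that Proposition~\ref{prop:thick} and Lemma~\ref{lem:exponent} apply. Then~\eqref{eq:deriv} gives, for a.e.\ $\delta\in[-\delta_0,\delta_0]$,
\[
\limsup_{n\to\infty}\E\big[\mathbf 1_{\Omega_n}|\psi_n'(\delta)-\alpha|\big]\le(C_1+10)\ep .
\]
The integrand is bounded by $5$. Integrating over $\delta$ and applying Lemma~\ref{lem:exponent}, we obtain
\[
\Big|\frac{\psi(\xi+\delta'')-\psi(\xi+\delta')}{\delta''-\delta'}-\alpha\Big|\le(C_1+10)\ep
\qquad\text{for all }-\delta_0\le\delta'<\delta''\le\delta_0 .
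\]
Thus $\psi$ is differentiable at $\xi$, with $\psi'(\xi)=\alpha$. Since $\gamma$ was arbitrary, $\psi$ is differentiable everywhere. The same inequality then shows that $\psi'$ is continuous at $\xi$.

As a function of $\xi$, the parameter $Q=\psi(\xi)/\xi$ is therefore $C^1$. Its derivative is $(\alpha-Q)/\xi$, which is negative because $\alpha\le2<Q$. By the inverse function theorem, $\xi$ is a $C^1$ function of $Q$, and hence of $\gamma$. So $d_\gamma=\gamma/\xi$ is $C^1$. By the chain rule,
\[
\frac{\gamma d_\gamma'-d_\gamma}{\gamma^2}=\frac{d}{d\gamma}\Big(\frac1\xi\Big)=\frac{1}{\xi(Q-\alpha)}\,\frac{dQ}{d\gamma}=-\frac{4-\gamma^2}{2\gamma^2\,\xi(Q-\alpha)} .
\]
Hence $d_\gamma>\gamma d'_\gamma$, and
\begin{equation}\label{eq:final}
\Delta_\gamma=\xi(Q-\alpha).\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Apply Proposition~\ref{prop:thick} with $\delta=0$, in which case $D^{\delta,n}=D$ for every $n$. Use the Borel--Cantelli lemma first under $\PP$ and then under $\mu_P$, and send $\ep,\rho\to0$ and $R\to\infty$. We find that a.s., for every geodesic $P$ and $\mu_P$-a.e.\ $w$, we have $H_n(w)/(n\log2)\to\alpha$. By Lemma~\ref{lem:circ}(a), it follows that $h_r(w)/\log r^{-1}\to\alpha$. By~\eqref{eq:final}, $\alpha=Q-\Delta_\gamma/\xi$.

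Take such a point $w$, other than an endpoint of $P$. Let $r=2^{-n}$ and let $z$ be a nearest point of $r\Z^2$, so that $B_r(w)\subset B_{2r}(z)\subset B_{3r}(w)$. By~\eqref{eq:reg}, \eqref{eq:mass} and Lemma~\ref{lem:circ}(a),
\[
\mu_P(B_{2r}(z))=r^{\xi Q+o(1)}e^{\xi H_n(w)}=r^{\xi(Q-\alpha)+o(1)} .
\]
By~\eqref{eq:final} and monotonicity in the radius, $\log\mu_P(B_r(w))/\log r\to\Delta_\gamma$ as $r\to0$.
\end{proof}

\end{document}
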